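\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}}

\begin{document}

\title{The Yang-Mills Plateau problem for smooth connections\\ in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

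\begin{abstract}
We minimize the Yang-Mills energy among smooth connections on a fixed $U(N)$- or $SU(N)$-bundle over a compact Riemannian $5$-manifold, with prescribed boundary values if there is a boundary. We prove that every minimizing sequence subconverges in the interior to a Yang-Mills connection with only isolated singularities. The energy lost in the interior is carried by a locally finite family of geodesics with integer multiplicities. On a closed manifold there are finitely many singular points and finitely many geodesics.\\
The main step is a regularity theorem near a line of instantons of arbitrary multiplicity. It rests on a sharp energy comparison with paths in the moduli space of framed instantons, and on the fact that the centred moduli space is a Ricci-flat cone containing no line. We also show that entire minimizers on $\R^5$ with linear energy growth and a flat tangent connection at infinity are pulled back from $\R^4$.\\

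\textit{MSC classes}: 58E15, 53C07, 49Q20, 53C26, 35B65.
\end{abstract}

\section{Introduction}

\subsection{Minimizing among smooth connections}
Let $M$ be a compact oriented Riemannian manifold, let $G$ be $U(N)$ or $SU(N)$, and let $\cE\to M$ be a Hermitian bundle of rank $N$ with structure group $G$. If $\partial M\ne\emptyset$, fix a smooth connection $\phi$ over $\partial M$. The Yang-Mills Plateau problem, in its classical form, concerns
\begin{equation}\label{problem}
m(\cE,\phi):=\inf\Big\{\YM(A)=\int_M|F_A|^2:\ A\text{ a smooth $G$-connection on }\cE,\ i_{\partial M}^*A=\phi\Big\}.
\end{equation}
We use $|\xi|^2=-\tr\xi^2$ on $\mathfrak u(N)$, so that an instanton of charge $Q$ on $\R^4$ has energy $8\pi^2Q$.

In dimension $4$, minimizing sequences converge away from finitely many points to a smooth Yang-Mills connection, possibly on another bundle. This is due to Sedlacek \cite{Sed} and Marini \cite{Mar}, building on Uhlenbeck \cite{Uh1,Uh2}. Our goal is the corresponding theorem in dimension $5$, the first supercritical one.

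\subsection{Weak connections and the gap phenomenon}
Petrache and Rivi\`ere \cite{PR1} introduced a weakly closed class of connections on singular bundles over $\mathbb B^5$. They showed that minimizers in this class exist and have isolated singularities; see also \cite{PR2,CR}. Their competitors may have point defects, at which $d\tr(F\wedge F)\neq0$. Such defects allow one to cut any thin tube of instantons, and this is why their minimizers are strongly compact.

For the same reason, minimizing in that class does not solve \eqref{problem}. The weak class does not remember the second Chern class, and even on a trivial bundle there can be a gap between the weak and the smooth infimum \cite{Iso}. The last part of the introduction of \cite{PR1} therefore turns to a relaxed energy and asks about its minimizers.

In \eqref{problem}, tubes of instantons do occur: shrinking instantons pulled back to $\Sp^1\times\Sp^4$ form a minimizing sequence. Strong compactness fails, and with it the usual dimension reduction. Even for sequences of exact solutions, the theory of \cite{Tian,TT,MR,NV} only places the singularities of the limit in a closed set of codimension at least $4$, or of zero measure in that dimension.

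The analogous problem for maps $\mathbb B^3\to\Sp^2$ is the regularity of minimizers of the relaxed energy of Bethuel, Brezis and Coron \cite{BBC}. Their singular set has locally finite length \cite{GMS}; see also \cite{Lin}. To our knowledge it is not known to be discrete, except in the axially symmetric problem of Hardt, Lin and Poon \cite{HLP}. For stationary harmonic maps into general smooth targets, it can be a Cantor set of dimension one \cite{JLY}.

\subsection{The main result}
We say that connections $A_k$ on bundles $\cE_k$ \emph{converge} on an open set to a connection $A$ on $\cE_\infty$ if there are locally uniformly bounded smooth homomorphisms $s_k:\cE_\infty\to\cE_k$ with
\begin{equation}\label{conv}
s_k^*s_k\to1,\qquad \nabla s_k\to0,\qquad F_{A_k}s_k-s_kF_A\to0,\qquad |F_{A_k}|\to|F_A|\qquad\text{in }L^2_{loc}.
\end{equation}
Here $\nabla$ is induced by $A$ and $A_k$. For unitary $s_k$ this is strong $L^2$ convergence of connections and curvatures up to gauge.

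\begin{theorem}[\textbf{structure of minimizing sequences}]\label{main}
Let $\dim M=5$, let $M^\circ$ be its interior, and let $(A_k)$ be any minimizing sequence for \eqref{problem}. There are a closed discrete set $S\subset M^\circ$, a smooth Yang-Mills $G$-connection $A$ on a bundle over $M^\circ\setminus S$, disjoint oriented geodesics $\gamma_j$ properly embedded in $M^\circ\setminus S$, and integers $Q_j\ge1$, such that along a subsequence:
\begin{enumerate}
\item the family $(\gamma_j)$ is locally finite in $M^\circ$, and $A_k\to A$ on $M^\circ\setminus(S\cup\bigcup_j\gamma_j)$;
\item as measures, respectively currents, on $M^\circ$,
\[
|F_{A_k}|^2\rightharpoonup|F_A|^2+8\pi^2\sum_jQ_j\cH^1|_{\gamma_j},\qquad
\tr(F_{A_k}\wedge F_{A_k})\rightharpoonup\tr(F_A\wedge F_A)+8\pi^2\sum_jQ_j[\gamma_j];
\]
\item every tangent connection at a point of $S$ is the radial extension of a smooth, non-flat Yang-Mills connection on $\Sp^4$.
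\end{enumerate}
If $M$ is closed, then $S$ is finite, the $\gamma_j$ are finitely many closed geodesics or arcs with endpoints in $S$, and the infimum \eqref{problem} equals $\YM(A)+8\pi^2\sum_jQ_j\,\mathrm{length}(\gamma_j)$.
\end{theorem}

In particular $A$ is smooth across the geodesics on which the energy concentrates. The proof is local, and applies to the following objects.

\begin{definition}\label{deflim}
A sequence of smooth unitary connections $A_k$, on bundles of rank $N$ over a Riemannian $5$-manifold, is \emph{locally minimizing} if its energies are locally bounded and the following holds. For every embedded closed ball $D$ there are $\eta_k\to0$ such that
\[
\YM(A_k;D)\le\YM(A';D)+\eta_k
\]
for every smooth Hermitian bundle with unitary connection $A'$ that coincides with the given one near $\partial D$. A weak limit $\mu$ of the measures $|F_{A_k}|^2\,d\mathrm{vol}$ is called a \emph{minimizing limit}.
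\end{definition}

We shall see that $A_k$ subconverges to a smooth Yang-Mills connection $A$ outside the closed set $\Sigma$ where $\mu$ has positive $1$-dimensional density. We call a point \emph{regular} if, near it, $A$ extends smoothly and
\[
\mu=|F_A|^2\,d\mathrm{vol}+8\pi^2Q\,\cH^1|_\ell
\]
for a geodesic $\ell$ and an integer $Q\ge0$. All other points are \emph{singular}.

\subsection{Regularity near a line of any multiplicity}

\begin{theorem}\label{allard}
Let $\mu_i$ be minimizing limits on $B_1\subset\R^5$, for metrics converging smoothly to the Euclidean one. Suppose that $\mu_i$ converges weakly to a measure carried by a straight line. Then, for $i$ large, every point of $B_{1/2}$ is regular for $\mu_i$.
\end{theorem}

The multiplicity of the line is arbitrary. Thus a thin tube of instantons cannot pinch, and nearly parallel tubes cannot collide. There is also a consequence of De Giorgi type.

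\begin{corollary}[entire minimizers]\label{bernstein}
Let $A$ be a smooth unitary connection on $\R^5$ which minimizes the energy in every ball and satisfies $\int_{B_r}|F_A|^2\le Cr$. If one tangent connection of $A$ at infinity is flat, then $A$ is gauge equivalent to the pull-back of an instanton by an orthogonal projection $\R^5\to\R^4$.
\end{corollary}

\subsection{The method}
Suppose that the curvature concentrates within distance $\sigma$ of a geodesic. We show that the energy of the tube exceeds its topological lower bound by $O(\sigma^2)$. We then compare it, up to $o(\sigma^2)$, with the kinetic energy of a path in the moduli space of framed instantons. This has to be done in the presence of a surrounding field whose energy may be much larger than $\sigma^2$.

A pinch corresponds to a path through the vertex of the centred moduli space, which is a Ricci-flat cone. The splitting theorem of Cheeger and Colding \cite{CC} implies that its link has diameter strictly less than $\pi$. So a nonconstant path through the vertex can be improved. Theorem \ref{allard} follows by induction on the multiplicity and a unique continuation argument.

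Several ingredients come from earlier work. Limits of minimizing sequences are treated as in F.-H. Lin's work on maps \cite{Lin}, and the overall scheme is that of Schoen and Uhlenbeck \cite{SU}. Viewing a connection as a path of $4$-dimensional slices is the method of \cite{PR1}. The principle that thin tubes are governed by the $L^2$ geometry of the moduli space goes back to Manton \cite{Man}, and is used for higher-dimensional instantons in \cite{DS,Wp}. Refined Kato inequalities and the Chern-Simons functional were used for curvature decay by R\aa de \cite{Rade}.

\subsection{What remains open}
We do not decide whether $S$ can be nonempty. We do not treat regularity at $\partial M$ or dimensions above $5$. The restriction to unitary groups is essential to Appendix \ref{app}, which uses a smooth hyperk\"ahler resolution of the moduli space.

\subsection{Plan of the paper}
Section \ref{sec:limits} contains the basic theory of minimizing limits. Section \ref{sec:tubes} analyses thin tubes. In Section \ref{sec:reg} we prove Theorems \ref{allard} and \ref{main} and Corollary \ref{bernstein}. Appendix \ref{app}, which is independent of the rest, proves the diameter bound.

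\section{Limits of minimizing sequences}\label{sec:limits}
We pass to subsequences freely. We write $F_k=F_{A_k}$, and assume that all the quadratic expressions $\langle F_k\otimes F_k\rangle$ converge as measures.

\subsection{Competitors}
Bounded connection forms with bounded distributional curvature may be used as competitors in Definition \ref{deflim}, since mollification approximates their energy. This covers piecewise smooth connections whose pull-backs to the interfaces agree.

\begin{lemma}[filling]\label{fill}
Let $D$ be bi-Lipschitz to a $5$-ball of radius $r$, and let $a$ be a piecewise smooth connection on a topologically trivial bundle over $\partial D$. For every $\eta>0$ and every extension of the bundle to $D$, there is an extension of $a$ with energy at most $Cr\,\YM(a)+\eta$.
\end{lemma}
\begin{proof}
For a round ball, use the radial extension outside $B_{\delta r}$ and a rescaled copy of any fixed extension inside. The first part has energy at most $r\,\YM(a)$, and the second has energy $O(\delta)$.
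\end{proof}

A minimizing sequence for \eqref{problem} is locally minimizing in $M^\circ$. Indeed, two extensions of a bundle from $\partial D$ to $D$ are isomorphic outside an arbitrarily small ball, and there Lemma \ref{fill} applies. If $G=SU(N)$, the trivialization of the determinant extends from $\partial D$ to $D$, and removing the trace of a competitor lowers its energy.

If $a_1=a_0+\beta$ are connections on a closed $4$-manifold $H$, their linear interpolation on $[0,\delta]\times H$ has energy at most
\begin{equation}\label{collar}
\delta^{-1}\|\beta\|_{L^2}^2+C\delta\big(\|F_{a_0}\|_{L^2}^2+\|F_{a_1}\|_{L^2}^2+\|\beta\|_{L^4}^4\big).
\end{equation}

The \emph{blow-up} of $\mu$ at $x$ at scale $r$ is the measure $r^{-1}\mu(x+r\,\cdot)$; it is a minimizing limit for the rescaled metric. By a diagonal argument, a weak limit of minimizing limits on a ball, for smoothly converging metrics, is again a minimizing limit.

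\subsection{Stationarity}
Let $\mathcal N(X,Y)=\lim\langle\iota_XF_k,\iota_YF_k\rangle$ and $\mathcal T=\mu\,g-2\mathcal N$, so that $\tr\mathcal T=\mu$. The energy of the pull-back of $A_k$ by the flow of a compactly supported vector field $X$ has second derivative bounded uniformly in $k$. Its first derivative therefore tends to $0$, which gives
\begin{equation}\label{stat}
\int\langle\mathcal T,\nabla X\rangle=0 .
\end{equation}
Put $f(r)=\mu(B_r(x))$, and let $\vartheta$ be the image of the tangential energy $\mu-\mathcal N(\partial_r,\partial_r)$ under the distance from $x$. Radial fields in \eqref{stat} give
\begin{equation}\label{poho}
rf'=2r\vartheta-(1+O(r^2))f .
\end{equation}
Since $\vartheta\le f'$, the function $e^{Cr^2}f(r)/r$ is nondecreasing, as in \cite{Price}.

For a tangent measure, $f(r)/r$ is constant. Hence $\mathcal N(\partial_r,\cdot)=0$, and \eqref{stat} with $X=\varphi(x)x$ shows that the measure is a \emph{cone} $dr\otimes\nu$, with $\nu$ a finite measure on $\Sp^4$.

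Finally, a symmetric tensor measure which satisfies \eqref{stat} and is carried by a geodesic $\ell$ has the form
\begin{equation}\label{constancy}
\theta\,\partial_t\otimes\partial_t\,\cH^1|_\ell,\qquad\theta\text{ constant}.
\end{equation}
To see this, test in Fermi coordinates $(t,y)$ with the fields $y_aV$, for arbitrary $V$, and then with $\zeta(t)\partial_t$.

\subsection{$\epsilon$-regularity}
\begin{proposition}\label{ereg}
There is $\epsilon_0>0$ with the following property. Suppose that the metric is $\epsilon_0$-close in $C^2$ to the Euclidean one on $B_1$, and that $\mu(B_1)\le\epsilon_0$. Then $A_k$ subconverges on $B_{1/2}$ to a smooth Yang-Mills connection $A$, and $\sup_{B_{1/4}}|F_A|^2\le C\mu(B_1)$.
\end{proposition}
\begin{proof}
Let $B=B_{3/4}$.

\step{1}{Decay of $\mu$.} Fix $x\in B$. By monotonicity $f(r)\le C\epsilon_0r$ for $r\le1/8$. We claim that $f(r)\le0.39\,r\vartheta(r)$ for a.e.\ $r$, where $\vartheta(r)$ is the density of $\vartheta$. This is clear unless $\vartheta(r)\le C\epsilon_0$.

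In that case choose $r_k\to r$ such that $A_k|_{\partial B_{r_k}(x)}$ has energy at most $\vartheta(r)+o(1)$. Rescale this sphere to $\Sp^4$ and put the restriction in Coulomb gauge $\alpha$, with $\|\alpha\|_{W^{1,2}}\le C\|F_\alpha\|_{L^2}$ (\cite{Uh1}, \cite[\S2.3]{DK}). The first eigenvalue on coclosed $1$-forms of $\Sp^4$ is $6$. So the extension $|x|\,(x/|x|)^*\alpha$ has energy
\[
\tfrac13\big(\|\alpha\|_{L^2}^2+\|d\alpha\|_{L^2}^2\big)+O(\|F_\alpha\|_{L^2}^3)\le\big(\tfrac7{18}+C\sqrt{\epsilon_0}\big)\|F_\alpha\|_{L^2}^2,
\]
and the claim follows. By \eqref{poho}, $rf'\ge4f$. Hence
\begin{equation}\label{morrey}
\mu(B_r(x))\le C\epsilon_0r^4 .
\end{equation}

\step{2}{Averaged parallel frames.} Choose $z_k\in B_{1/2}$ with $\int_B|F_k(w)||w-z_k|^{-3}dw\le C\sqrt{\epsilon_0}$. Use the radial gauge centred at $z_k$, in which $\|A_k\|_{L^1(B)}\le C\sqrt{\epsilon_0}$. In these gauges $F_k\rightharpoonup\Phi$ in $L^2$, with $|\Phi|^2\le\mu$.

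Let $U_k(x,y)$ be parallel transport along the segment from $y$ to $x$. Its covariant derivative in $x$ is, up to sign,
\[
\int_0^1U_k(x,w)\,F_k(w)(x-y,\cdot)\,U_k(w,y)\,t\,dt,\qquad w=y+t(x-y).
\]
Hence $U_k$ is bounded in $W^{1,1}(B\times B)$, and we may assume that it converges a.e. Also $\|U_k-1\|_{L^1}\le C\sqrt{\epsilon_0}$.

Put $s_k(x)=|B|^{-1}\int_BU_k(x,y)\,dy$. Then $s_k\to s$ a.e. Changing variables from $y$ to $w$ gives
\[
\nabla_{A_k}s_k(x)=\int_BK_k(x,w)[F_k(w)]\,dw,
\]
where $|K_k|\le C|x-w|^{-4}$ and $K_k$ converges a.e. The region $|x-w|<\delta$ contributes $O(\delta)$ in $L^2$, and the rest converges boundedly a.e. So $\nabla_{A_k}s_k\to\omega$ strongly in $L^2$. By \eqref{morrey},
\[
|\omega(x)|\le C\int_B|\Phi(w)||x-w|^{-4}dw\le C\sqrt{\epsilon_0}.
\]
The matrix $h=s^*s$ satisfies $dh=\omega^*s+s^*\omega$. It is therefore Lipschitz and uniformly close to $1$. Replacing $s_k$ by $s_kh^{-1/2}$, we may assume that $s$ is unitary.

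\step{3}{The limit connection.} The form $A=s^*\omega$ is bounded and skew-Hermitian. Passing to the limit in
\[
d(s_k^*\nabla_{A_k}s_k)=(\nabla_{A_k}s_k)^*\wedge\nabla_{A_k}s_k+s_k^*F_ks_k
\]
gives $F_A=s^*\Phi s$. For a test form $\eta$, the variations $s_k\eta s_k^*$ are bounded, and their covariant derivatives converge in $L^2$. The first variation of the energy of $A_k$ in these directions tends to $0$, so $d_A^*F_A=0$.

Since $A$ is bounded and $d_AF_A=0$, elliptic estimates for $d+d^*$ give $F_A\in L^p_{loc}$ for all $p$. Uhlenbeck's theorem \cite{Uh1}, applied to mollifications of $A$, gives local $W^{1,p}$ Coulomb gauges, in which $A$ is smooth. We absorb these gauges into $s_k$ and smooth $s_k$. This gives the first two conditions of \eqref{conv}.

\step{4}{No loss of energy.} By Fatou's lemma there is a ball $B_{1/2}\subset B'\Subset B$ with $\mu(\partial B')=0$ such that, along a subsequence, these two conditions hold on $\partial B'$ and $A_k|_{\partial B'}$ has small energy. Let $\alpha_k\rightharpoonup\alpha$ be the restrictions in Coulomb gauge. In these gauges $s_k$ converges weakly in $W^{1,2}(\partial B')$ to a unitary map $u$ with $du=uA-\alpha u$.

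Thus $u\in W^{1,4}(\partial B',U(N))$, a space in which smooth maps are dense. So, in suitable smooth gauges, $(A_k-A)|_{\partial B'}$ tends to $0$ in $L^2$ and is bounded in $L^4$. By \eqref{collar} we can join $A_k|_{\partial B'}$ to a slightly shrunken copy of $A|_{B'}$ at a cost tending to $0$. Hence $\mu(B')\le\int_{B'}|\Phi|^2$, and $F_k\to\Phi$ strongly in $L^2(B')$. The pointwise bound is the $\epsilon$-regularity estimate for smooth solutions \cite{Nak88}.
\end{proof}

It follows that $\Sigma=\{x:\lim_{r\to0}\mu(B_r(x))/r>0\}$ is closed. On the overlap of two balls outside $\Sigma$, the products $s_k'^*s_k$ subconverge to a parallel unitary isomorphism between the two local limits. These isomorphisms form a cocycle. We obtain a connection $A$ on the complement of $\Sigma$, and a partition of unity gives \eqref{conv} there. If the $A_k$ are $SU(N)$-connections, the limit of $\det s_k$ is a parallel trivialization of the determinant. The connection attached to a tangent measure is called a \emph{tangent connection}.

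\subsection{Replacing the sequence by its limit}
\begin{lemma}\label{replace}
Let $\mu$ be a minimizing limit on a ball, and let $K$ be a compact set disjoint from $\Sigma$. Without changing the limit measures, we may assume that $A_k=A$ near $K$.
\end{lemma}
\begin{proof}
Choose a smooth compact neighbourhood $W$ of $K$, disjoint from $\Sigma$, such that \eqref{conv} holds in $L^2(H)$ for $H=\partial W$. On $H$ put
\[
\tilde s_k=(1+\nabla^*\nabla)^{-1}s_k,\qquad\omega_k=\nabla\tilde s_k .
\]
Then $\tilde s_k$ is uniformly bounded, $\omega_k\to0$ in $L^2$, and $\nabla^*\omega_k=s_k-\tilde s_k\to0$ in every $L^p$, $p<\infty$. Since $|F_k|^2$ is equi-integrable on $H$, also $d_\nabla\omega_k=F_k\tilde s_k-\tilde s_kF_A\to0$ in $L^2$. The Weitzenb\"ock formula gives
\[
\|\nabla\omega_k\|_{L^2}^2\le o(1)+C\int_H|F_k||\omega_k|^2 .
\]
Split $|F_k|$ into a bounded part and a part small in $L^2$. The Kato and Sobolev inequalities then give $|\omega_k|\to0$ in $W^{1,2}(H)$.

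By Hardy's inequality, $\sup_x\int_H|\omega_k|^2\dist(x,\cdot)^{-2}\to0$. Since
\[
|\Delta(\tilde s_k^*\tilde s_k)|\le C(|\omega_k|^2+|\nabla^*\omega_k|),
\]
Green's formula shows that $\tilde s_k^*\tilde s_k\to1$ uniformly. The unitary part of $\tilde s_k$ is then a smooth isomorphism under which $A_k-A\to0$ in $L^4(H)$.

Replace $A_k$ by $A$ in $W$, with a thin collar as in \eqref{collar}. The energy changes by $o(1)$, so the new sequence is locally minimizing.
\end{proof}

\section{Thin tubes}\label{sec:tubes}

\subsection{The blow-up of a thin tube}
Fix a small constant $\epsilon_1=\epsilon_1(N)>0$. The \emph{width} of $\mu$ about a geodesic $\ell$ in a set $\Omega$ is
\[
w(\ell,\Omega)=\sup\big\{\dist(p,\ell):\ p\in\Omega,\ \ p\in\Sigma\ \text{ or }\ \dist(p,\ell)^2|F_A(p)|>\epsilon_1\big\},
\]
with $\sup\emptyset=0$. We use Fermi coordinates $(t,y)\in\R\times\R^4$ about $\ell$, and put $r=|y|$ and $\cC=\{|t|\le4,\ r\le1\}$. In this section, balls written without a centre lie in $\R^4$.

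\begin{definition}
Let $\mu_i$ be minimizing limits on a fixed neighbourhood of $\cC$, in Fermi coordinates of geodesics $\ell_i$, for metrics converging smoothly to the flat one. The sequence is \emph{thin, with scales $\sigma_i$}, if:
\begin{itemize}
\item $\mu_i(B_s(x))\le M_0s$ for all balls, and $\mu_i\rightharpoonup0$ away from the axis;
\item $w(\ell_i,\cC)\le\sigma_i$, where $0<\sigma_i\to0$.
\end{itemize}
\end{definition}

Write a curvature as $F=dt\wedge E+B$, where $B=B^++B^-$ is the curvature of the slice. In the flat metric,
\begin{equation}\label{split}
|F|^2=c+\big(|E|^2+2|B^+|^2\big),\qquad c=|B^-|^2-|B^+|^2 .
\end{equation}
We call $c$ the charge density and the bracket the \emph{excess}. Let $\cX_i$ be the limit of the excess along the sequence defining $\mu_i$. By the Bianchi identity, for test functions $\varphi(y)$,
\begin{equation}\label{cont}
\frac d{dt}\int\varphi\,c\,dy=2\int d\varphi\wedge\langle E\wedge B\rangle=:\int\nabla\varphi\cdot j\,dy,\qquad |j|\le\sqrt2\,|E|\,(|B^-|+|B^+|).
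\end{equation}

\begin{proposition}\label{blow}
A thin sequence subconverges to $\theta\cH^1$ on the axis, where $\theta=8\pi^2Q$ and $Q$ is an integer. Suppose $Q\ge1$. Then there is a weakly continuous family of measures $\nu_t$ on $\R^4$, $|t|<3$, with
\begin{equation}\label{nutail}
\nu_t(\R^4)=\theta,\qquad\nu_t(\{|y|>s\})\le Cs^{-4}.
\end{equation}
Let $z(t)$ be the mean and $\rho(t)^2$ the variance of $\nu_t/\theta$. Along a subsequence, and for a suitable orientation of $\R^4$, the following hold.
\begin{enumerate}
\item[(a)] $\cX_i([-3,3]\times B_{\sqrt{\sigma_i}})\le C\sigma_i^2$.
\item[(b)] If $t_i\to t\in(-3,3)$, the blow-ups of $\mu_i$ at $(t_i,0)$ at scale $\sigma_i$ converge to $\cH^1\otimes\nu_t$.
\item[(c)] There is $c_0=c_0(N,Q)\in[0,1)$ such that, for $-3<\tau_1<\tau_2<3$ and $\rho_j=\rho(\tau_j)$,
\begin{equation}\label{key}
(\tau_2-\tau_1)\int_{\tau_1}^{\tau_2}\big(|z'|^2+|\rho'|^2\big)\le|z(\tau_2)-z(\tau_1)|^2+\rho_1^2+\rho_2^2+2c_0\rho_1\rho_2 .
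\end{equation}
\item[(d)] If $\ell_i'$ are geodesics of the form $y=\sigma_iz_i(t)$, with $z_i\to z_0$ in $C^1$, then
\[
\limsup_i\sigma_i^{-1}w(\ell_i',\cC\cap\{|t|\le2\})\le C\max_{|t|\le2}\,(\rho+|z-z_0|).
\]
\end{enumerate}
The constants $C$ depend only on $N$ and $M_0$.
\end{proposition}

The proof takes up the rest of this section. We drop the index $i$. The metric differs from the flat one by $O(\kappa r^2)$, its first derivatives are $O(\kappa r)$ and its curvature is $O(\kappa)$, where $\kappa\to0$. We fix $\Lambda\ge16$ and put
\[
R=\Lambda\sqrt\sigma,\qquad\gamma=\sigma^{1/10}.
\]
Constants do not depend on $\Lambda$, and $o(1)$ refers to $i\to\infty$ with $\Lambda$ fixed. For an open interval $J$, let $J_n$ be its $n\gamma$-neighbourhood; all intervals lie in $[-3.8,3.8]$. Define
\begin{gather*}
X(J)=\cX(J\times B_R),\qquad Y(J)=\mu(J\times\{R/4\le r\le20R\}),\\
Z(J)=X(J)+Y(J)+\sigma^2,\qquad Y_0(J)=\mu(J\times\{\sqrt\sigma\le r\le2\sqrt\sigma\}).
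\end{gather*}

\subsection{Curvature estimates outside the core}
\begin{lemma}\label{neck}
Suppose that $w(\ell,\cC)\le\sigma$ and that $\kappa$ is small. Then
\begin{equation}\label{pointwise}
|F_A|\le b+C\sigma r^{-3}\qquad\text{for }|t|\le3.9,\ \sigma<r\le\tfrac12,
\end{equation}
with $b\le C$. For a thin sequence one can take $b\to0$, and
\begin{equation}\label{annulus}
Y(J)\le o(\sigma^2)+C\Lambda^{-2}\,Y_0(J_1).
\end{equation}
\end{lemma}
\begin{proof}
In any orthonormal frame, the equations $d_AF=d_A^*F=0$ express each component of $\nabla_1F$ as a sum of at most three components of the $\nabla_jF$, $j\ge2$. No component is used twice. Hence $|\nabla F|^2\ge\frac43|\nabla|F||^2$. By the Bochner formula, $v=|F_A|^{2/3}$ satisfies
\begin{equation}\label{bochner}
\Delta v\ge-C(|F_A|+\kappa)v,
\end{equation}
weakly, and classically where $v>0$.

Let $e_\pm=(\pm4,0)$. The function
\[
H(p)=r^{-1/3}\big(|p-e_+|^{-1}+|p-e_-|^{-1}\big)+\sigma^{1/3}r^{-5/3}
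\]
satisfies $\Delta H\le-(\frac59-C\kappa)r^{-2}H$. Moreover $v\le r^{-4/3}\le CH$ on the boundary of $\cC\cap\{r\ge2\sigma\}$. As $\epsilon_1$ is small, the maximum principle for $v/H$ gives
\begin{equation}\label{rough}
v\le C(r^{-1/3}+\sigma^{1/3}r^{-5/3})\qquad\text{for }|t|\le3.99,\ r\geq 2\sigma .
\end{equation}

Now test \eqref{bochner} with the Green function at $p$ times two cut-offs, one near $\partial\cC$ and one on $\{s\le r\le2s\}$. For $r(p)\ge4s$ we get
\begin{equation}\label{green}
v(p)\le C\int_{r\ge s}v+C\int_{r\ge s}\frac{v^{5/2}+\kappa v}{|p-q|^3}\,dq+\frac C{s^2}\int_{s\le r\le2s}\frac{v}{|p-q|^3}\,dq,
\end{equation}
where the integrals are over the support of the outer cut-off. A source $f(r)$ has potential at most $C\int f(r')r'^3\max(r,r')^{-2}dr'$.

Take $s=2\sigma$. By \eqref{rough},
\[
v^{5/2}\le C\min(v^{5/2},r^{-5/6})+C\sigma^{5/6}r^{-25/6}.
\]
The second summand and the last integral in \eqref{green} contribute $C\sigma^{2/3}r^{-2}$. All other terms are bounded. For a thin sequence they tend to $0$ uniformly, because $v\to0$ locally uniformly off the axis by Proposition \ref{ereg}. This proves \eqref{pointwise}; for $r\le8\sigma$ it is immediate.

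Next take $s=\sqrt\sigma$ and $R/4\le r(p)\le20R$, with the outer cut-off inside the region where \eqref{pointwise} holds. Now $v^{5/2}\le o(1)+C\sigma^{5/3}r^{-5}$, whose potential is $o(1)+O(\sigma^{1/6})$. Let $\bar v(t)$ be the average of $v$ on $\{t\}\times\{s\le r\le2s\}$. Then
\[
v(p)\le o(1)+C\sigma\int\frac{\bar v(t')\,dt'}{(R+|t-t'|)^3}.
\]
The range $|t-t'|\ge\gamma$ contributes at most $C\sigma^{2/3}\gamma^{-2}=o(1)$. The kernel has $L^1$ norm $C\Lambda^{-2}$, and $\int_{J_1}\bar v^3\le C\sigma^{-2}Y_0(J_1)$. Young's inequality gives
\[
Y(J)\le CR^4\big(o(1)+\Lambda^{-6}\sigma^{-2}Y_0(J_1)\big),
\]
which is \eqref{annulus}.
\end{proof}

Up to the excess, the energy decays as fast as that of an instanton.

\begin{lemma}\label{tails}
For $2\sigma\le s\le R$ and $|J|\ge\gamma/2$,
\begin{equation}\label{tail}
\mu(J\times\{s\le r\le R\})\le C\Big(|J|\frac{\sigma^4}{s^4}+Z(J_1)\Big),\qquad
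\int_{J\times B_R}r^2d\mu\le C\big(|J|\sigma^2+R^2Z(J_1)\big).
\end{equation}
\end{lemma}
\begin{proof}
Fix $t$ and work with $A$ on the slice. Put
\[
u(s)^2=\int_{s\le r\le R}|B^-|^2,\qquad m_\pm(s)^2=s\int_{r=s}|B^\pm|^2,\qquad
\zeta=\int_{2\sigma\le r\le R}|B^+|^2+R^4\sup_{r=R}|F_A|^2 .
\]
On each sphere, rescaled to $\Sp^3$, the connection has a Coulomb gauge $\alpha$ with $\|\alpha\|_{W^{1,2}}\le C\|F_\alpha\|_{L^2}$. By \eqref{pointwise}, $\|F_\alpha\|_{L^2}\le Ch(s)$ with $h(s)=s^2+\sigma/s$. The eigenvalues of $*d$ on coclosed $1$-forms of $\Sp^3$ have modulus at least $2$. So the Chern-Simons integral satisfies
\[
|CS(\alpha)|\le\big(\tfrac12+Ch\big)\|F_\alpha\|_{L^2}^2\le\big(\tfrac14+Ch\big)(m_-+m_+)^2 .
\]
The integral of $c$ over an annulus is the difference of two such integrals; by continuity in $s$ there is no integer ambiguity. Hence
\[
u\le(\tfrac12+Ch)(m_-+m_+)+C\sqrt\zeta .
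\]
It follows that $m_-^2\ge(4-Ch)u^2-Cu(m_++\sqrt\zeta)$. Since $m_-^2=-2suu'$, we obtain
\[
(s^2u)'\le\frac{Ch}{s}\,s^2u+Cs(m_++\sqrt\zeta).
\]
On $[2\sigma,R]$ we have $\int h\,ds/s\le C$ and $\int m_+^2\,ds/s\le\zeta$. Also $u(2\sigma)\le C$ by \eqref{pointwise}. Gronwall's inequality gives
\[
u(s)\le C(\sigma^2s^{-2}+\sqrt\zeta).
\]
By \eqref{bochner} and the mean value inequality, $\int_J\zeta\,dt\le CZ(J_1)$. This proves the first estimate. The second follows by integration in $s$.
\end{proof}

\subsection{From a slice to an instanton}
Give $\R^4\cup\{\infty\}$ the round metric $(1+r^2/R^2)^{-2}|dy|^2$. Let $\Psi:\R^4\to\R^4\cup\{\infty\}$ be a smooth radial map of bounded Lipschitz constant which is the identity on $B_{4R}$, sends the complement into $\{r\ge4R\}\cup\{\infty\}$, and equals $\infty$ outside $B_{8R}$. If $p$ is a connection on the sphere with a framing at $\infty$, then $\Psi^*p$ is the product connection outside $B_{8R}$.

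\begin{lemma}\label{flow}
Let $a$ be a smooth connection on $\R^4$ of charge $Q\ge1$, equal to the product connection outside $B_{2R}$. Put $x=\|F_a^+\|_{L^2}^2$, and let $\lambda^2\ge\int r^2|F_a|^2+R^2x$. Suppose that $\lambda/R$ is small. Then there is a framed instanton $p$ of charge $Q$ with $\int r^2|F_p|^2\le C\lambda^2$, such that:
\begin{enumerate}
\item $a$ is joined to $\Psi^*p$ by a path of $L^2$ length at most $CR\sqrt x$. The connections on this path equal the product connection outside $B_{8R}$, and satisfy $\|F^+\|_{L^2}^2\le Cx$ and $\int r^2|F|^2\le C\lambda^2$.
\item The charge densities satisfy $|\int\varphi\,(c_a-c_p)|\le CR\sqrt x\,\|\nabla\varphi\|_{L^\infty}$ for $\varphi\in C_c^\infty(B_R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run the Yang-Mills flow $\dot a=-d_a^*F$ on the round sphere. Since $x$ is small, the Weitzenb\"ock formula for self-dual forms and the Sobolev inequality give $\|\dot a\|_{L^2}\ge(CR)^{-1}\|F^+\|_{L^2}$. As $\frac d{d\tau}\|F^+\|_{L^2}^2=-\|\dot a\|_{L^2}^2$, the flow has length at most $CR\sqrt x$.

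Waldron \cite{Wal} proves that the flow exists for all time if $\|F^+\|_{L^2}$ is small. He also proves that it converges smoothly, without bubbling, if an Uhlenbeck limit is anti-self-dual with vanishing self-dual second cohomology. On the round sphere both conditions follow from the same Weitzenb\"ock formula. Let $p$ be the limit, with the framing of $a$ at $\infty$. Statement 2 follows from \eqref{cont}.

For a Lipschitz function $f$, integration by parts gives
\[
\frac d{d\tau}\|fF\|_{L^2}\le C\|\nabla f\|_{L^\infty}\|\dot a\|_{L^2}.
\]
With $f=\min(r,R)$ this yields $\|fF\|_{L^2}\le C\lambda$ along the flow. So $p$ has small energy outside $B_{C\lambda}$, and \eqref{decay} gives $\int r^2|F_p|^2\le C\lambda^2$.

With $f$ a cut-off vanishing on $B_{2R}$, we see that the energy in the cap $\{r\ge3R\}$ stays below $Cx$. On this cap the solution extends smoothly to negative times by the flat connection. The $\epsilon$-regularity estimate for the flow \cite{Str,Wal} gives $|F|\le C\sqrt x\,R^{-2}$ on $\{r\ge3.5R\}$, in the round metric. There $(\partial_\tau-\Delta)|\dot a|\le CR^{-2}|\dot a|$. The parabolic mean value inequality then gives
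\[
\int_0^\infty R^2\sup_{r\ge4R}|\dot a|\,d\tau\le C\int_0^\infty\|\dot a\|_{L^2}\,d\tau\le CR\sqrt x .
\]
The pull-back of the flow by $\Psi$ therefore satisfies statement 1. To make the path piecewise smooth, replace its far end by a segment.
\end{proof}

\subsection{The energy comparison}
For framed instantons $p_1,p_2$, let $D(p_1,p_2)$ be the quantity defined in \eqref{defD}.

\begin{lemma}\label{compare}
The limit density is $\theta=8\pi^2Q$ with $Q$ an integer, and for a suitable orientation $Z((-3.6,3.6))\le CR$.

Suppose $Q\ge1$, and let $J=(\tau_1,\tau_2)\subset(-3.5,3.5)$ have length bounded below. Put $\lambda^2=\sigma^2+R^2Z(J_2)/\gamma$. Then there are framed instantons $p_1,p_2$ with $\int r^2|F_{p_j}|^2\le C\lambda^2$ such that
\begin{equation}\label{comp}
X(J)\le(1+o(1))\frac{D(p_1,p_2)^2}{|J|}+CY(J_2)+C\Lambda^{-4}\sigma^2+o(1)Z(J_2).
\end{equation}
\end{lemma}
\begin{proof}
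By Lemma \ref{replace} we may assume that $A_k=A$ on the region $\{R/2\le r\le10R,\ |t|\le3.8\}$. For each $i$ we fix $k$ so large that $A_k$ is minimizing up to $\sigma^3$, and that the bounds on limit measures used below hold for $A_k$ up to $\sigma^3$.

\step{1}{Separating the tube from the surrounding field.} In this region $A$ has a gauge $\alpha$ with $|\alpha|\le CRf(t)$, where $f(t)$ is the supremum of $|F_A|$ over the part of the region within distance $2R$ of the slice $t$. To construct it, take such a gauge on the sphere $r=R$ in each slice $t\in R\mathbb Z$ \cite{Uh2}. Extend it by parallel transport in $r$ and $t$. The transition functions have gradient at most $CRf$, so they are close to constants. Remove the constants one after another, and interpolate.

Let $\chi$ be a cut-off with $|d\chi|\le C/R$, equal to $0$ on $J_{1/2}\times\{2R\le r\le8R\}$ and to $1$ outside $J_1\times\{R\le r\le9R\}$. Replace $\alpha$ by $\chi\alpha$, and call the resulting connection $A^\flat$. On the region above its curvature is
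\[
\chi F_A+d\chi\wedge\alpha-\chi(1-\chi)\alpha\wedge\alpha=O(f).
\]
By the mean value inequality, $R^4\int_{J_1}f^2\le CY(J_2)$. So $A^\flat$ is minimizing up to $CY(J_2)+\sigma^3$.

For $t\in J_{1/2}$, the slice of $A^\flat$ over $B_{8R}$ extends by the product connection to a connection $a_t$ on $\R^4$. Its charge $Q$ is a bounded integer independent of $t$. We orient $\R^4$ so that $Q\ge0$. By \eqref{split}, the flat energy of $A^\flat$ on $[t_1,t_2]\times B_{8R}$ equals
\[
8\pi^2Q(t_2-t_1)+\text{excess}.
\]
The same formula holds for every competitor with the same boundary values. Passing to the true metric changes an energy by $O(\kappa\int r^2|F|^2)$.

\step{2}{A rough competitor.} Perform Step 1 for $J=(-3.6,3.6)$, with $1/20$ in place of $\gamma$. Choose $t_1,t_2$ on the two sides of $J$ such that the $a_{t_j}$ have bounded energy. On $[t_1+R,t_2-R]$ use the constant path $\Psi^*p$, where $p$ is a very small instanton of charge $Q$ (the product connection if $Q=0$). The boundary of each of the two remaining pieces has total charge zero. By Lemma \ref{fill}, each piece can be filled with energy at most $CR$.

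Since $Y\le C\sigma$ by \eqref{pointwise}, we get $Z((-3.6,3.6))\le CR$. Also by \eqref{pointwise}, the region $r\ge\sqrt\sigma$ carries energy $o(1)$. Hence $\theta=8\pi^2Q$, and neither $Q$ nor the orientation depends on $\Lambda$ or $J$.

\step{3}{A sharp competitor.} Now perform Step 1 for the given $J$, and write $Z=Z(J_2)$. By Lemma \ref{tails} we can choose $t_1\le\tau_1$ and $t_2\ge\tau_2$ in $J_{1/2}$ such that
\[
\|F^+_{a_{t_j}}\|_{L^2}^2\le CZ/\gamma,\qquad\int r^2|F_{a_{t_j}}|^2\le C\lambda^2 .
\]
By Step 2, $Z/\gamma^2\to0$, and so $\lambda/R\to0$. Lemma \ref{flow} gives instantons $p_j$. We traverse the path from $a_{t_1}$ to $\Psi^*p_1$, and the path from $\Psi^*p_2$ to $a_{t_2}$, each in time $R$. The resulting excess is at most $CRZ/\gamma=o(1)Z$.

In the remaining time we follow, at constant speed, the path of instantons $p(t)$ from Proposition \ref{diam}. Its length is at most $D(p_1,p_2)$, and $\int r^2|F_{p(t)}|^2\le C\lambda^2$ along it. Choose $\xi$, vanishing at $\infty$, such that $\beta=\dot p-d_p\xi$ is harmonic, and use the connection $\Psi^*(p(t)+\xi\,dt)$. By \eqref{decay}, $\xi$ is Lipschitz on the sphere, and the excess of a slice is at most
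\[
(1+C\lambda^2R^{-2})\|\beta\|_{L^2}^2+C\lambda^4R^{-4}.
\]
Here $\lambda^4R^{-4}\le C\Lambda^{-4}\sigma^2+o(1)Z$.

The endpoints of the three paths need only match as framed connections, because Definition \ref{deflim} lets us choose the bundle. The metric errors, for $A^\flat$ and for the competitor, are $O(\kappa\lambda^2)+o(1)Z=o(1)Z$. Comparing the two excesses gives \eqref{comp}.
\end{proof}

\subsection{Proof of Proposition \ref{blow}}
\step{1}{The excess is $O(\sigma^2)$.} By \eqref{tail}, $Y_0(J)\le CZ(J_1)$. In \eqref{comp} we have $D(p_1,p_2)^2\le C\sigma^2+o(1)Z(J_2)$. Together with \eqref{annulus} this gives, for $(-3,3)\subset J\subset(-3.5,3.5)$,
\[
Z(J)\le C\sigma^2+(C\Lambda^{-2}+o(1))\,Z(J_4).
\]
Fix $\Lambda=\Lambda_0$ so that the factor in brackets is eventually at most $1/2$, and iterate about $1/(20\gamma)$ times. This gives $Z((-3.2,3.2))\le C\sigma^2$, and in particular (a).

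Consequently $Y_0((-3.1,3.1))\le C\sigma^2$. For every fixed $\Lambda\ge\Lambda_0$, we apply \eqref{annulus} and sum over dyadic annuli to get
\begin{equation}\label{final}
Y((-3,3))\le(C\Lambda^{-2}+o(1))\sigma^2,\qquad Z((-3,3))\le C\sigma^2 .
\end{equation}

\step{2}{The measures $\nu_t$.} For each $i$, take $k$ so large that $A_k$ approximates $\mu_i$ well at scale $\sigma$ and satisfies \eqref{final}. For a test function $\varphi$ put
\[
M_\varphi(t)=\int\varphi(y/\sigma)\,c(t,y)\,dy .
\]
By \eqref{cont}, \eqref{final} and the mass bound,
\[
|M_\varphi(t)-M_\varphi(t')|\le C_\varphi(|t-t'|+R)^{1/2}.
\]
So, along a subsequence, $M_\varphi(t)\to\int\varphi\,d\nu_t$ locally uniformly in $t$.

The energy and charge densities differ by the excess, whose total mass is $O(\sigma^2)$. Hence $\nu=dt\otimes\nu_t$ is the limit of the images of $\mu_i$ under $(t,y)\mapsto(t,y/\sigma)$. In particular $\nu_t\ge0$, and it is independent of $\Lambda$ and of the choice of $k$. The excess is also negligible after a blow-up at scale $\sigma$, which gives (b). Finally \eqref{tail} gives \eqref{nutail}, so $z$ and $\rho$ are continuous.

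\step{3}{Lower bound.} By \eqref{cont} and the Cauchy-Schwarz inequality, the images of $j/\sigma$ subconverge to a measure $V\nu$. It satisfies $\partial_t\nu+\operatorname{div}_y(V\nu)=0$ and
\[
\int_{J\times\R^4}|V|^2d\nu\le2\liminf\sigma^{-2}X(J).
\]
By \eqref{nutail} we may test with $y$ and $|y|^2$. This gives
\[
z'=\theta^{-1}\int V\,d\nu_t,\qquad(\rho^2)'=2\theta^{-1}\int(y-z)\cdot(V-z')\,d\nu_t .
\]
Thus $z,\rho\in W^{1,2}$ and $|z'|^2+|\rho'|^2\le\theta^{-1}\int|V|^2d\nu_t$. Therefore
\begin{equation}\label{lower}
\frac\theta2\int_J\big(|z'|^2+|\rho'|^2\big)\le\liminf\sigma^{-2}X(J).
\end{equation}

\step{4}{Upper bound.} Apply Lemma \ref{compare} to $J=(\tau_1,\tau_2)$. By \eqref{final} we now have $\lambda\le C\sigma$. In Lemma \ref{flow} we have $R\sqrt x\le CR\sigma\gamma^{-1/2}=o(\sigma)$. By statement 2 of that lemma and Step 2, the energy measures of $p_j$, rescaled by $\sigma$, converge to $\nu_{\tau_j}$. By \eqref{decay} their first and second moments converge too.

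So $\sigma^{-2}D(p_1,p_2)^2$ tends to $\theta/2$ times the right side of \eqref{key}. Combining \eqref{comp}, \eqref{final} and \eqref{lower}, and letting $\Lambda\to\infty$, we obtain (c).

\step{5}{The width.} Let $q_i$ be a point counted in $w(\ell_i',\cC\cap\{|t|\le2\})$, at distance $s_i\sigma_i$ from $\ell'_i$. By \eqref{pointwise} with $b\to0$, and since $F_A\to0$ away from the axis, $s_i$ is bounded. Suppose that $s_i\to s>0$, and that the rescaled coordinates of $q_i$ tend to $(t,y)$.

By (b) and Proposition \ref{ereg}, $\nu_t(\overline{B_{s/2}(y)})\ge1/C$. Since $|y-z_0(t)|=s$, this gives
\[
s^2\le C\int|y'-z_0(t)|^2d\nu_t(y')=C\theta\big(\rho(t)^2+|z(t)-z_0(t)|^2\big),
\]
which is (d). \qed

\begin{corollary}\label{harnack}
For a thin sequence with $Q\ge1$, along the subsequence of Proposition \ref{blow}:
\begin{enumerate}
\item either $\rho>0$ on $(-3,3)$, or $\rho\equiv0$ and $z$ is affine;
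\item there is $C_0=C_0(N,M_0)\ge1$ such that
\[
\limsup\sigma_i^{-1}w(\ell_i,\cC\cap\{|t|\le2\})\le C_0\limsup\sigma_i^{-1}w(\ell_i,\cC\cap\{|t|\le1\}).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\bar z'$ be the average of $z'$ on $(\tau_1,\tau_2)$. Then \eqref{key} reads
\begin{equation}\label{key2}
(\tau_2-\tau_1)\int_{\tau_1}^{\tau_2}\big(|z'-\bar z'|^2+|\rho'|^2\big)\le\rho_1^2+\rho_2^2+2c_0\rho_1\rho_2 .
\end{equation}
If $\rho$ vanishes at the midpoint, the left side is at least $2(\rho_1^2+\rho_2^2)$. Since $c_0<1$, this forces $\rho_1=\rho_2=0$. So the zero set of $\rho$ is open and closed. If $\rho\equiv0$, then \eqref{key2} shows that $z$ is affine.

For statement 2, let $\eta$ be any number larger than the $\limsup$ on the right. Apply Proposition \ref{blow} to the cylinder $\frac14\cC$, with width at most $\eta\sigma_i$. By \eqref{nutail} and (b), $\rho+|z|\le C\eta$ on $[-\frac12,\frac12]$. For $t\in(\frac12,2]$, inequality \eqref{key2} on $(-\frac12,t)$ gives
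\[
\frac{(\rho(t)-C\eta)_+^2}{t-\frac12}\le\frac{(\rho(t)+C\eta)^2}{t+\frac12}.
\]
Hence $\rho(t)\le C\eta$. By \eqref{key2} again, $z$ is within $C\eta$ of an affine function on $[-\frac12,t]$, so $|z(t)|\le C\eta$. The same holds for negative $t$. Now use (d) with $z_0=0$.
\end{proof}

\section{Regularity results}\label{sec:reg}

\subsection{Proof of Theorem \ref{allard}}
Suppose that the theorem fails. After translating and rescaling, we obtain minimizing limits $\mu_i$ on $B_{10}\subset\R^5$, for metrics tending to the flat one, which are singular at $0$ and converge to a measure carried by a line. By \eqref{constancy} and Propositions \ref{ereg} and \ref{blow}, the line passes through $0$ and has constant density $\theta_*=8\pi^2Q_*$, with $Q_*\ge1$. We choose such a sequence with $Q_*$ minimal.

By monotonicity, all the rescalings below satisfy the mass bound with one constant $M_0=M_0(\theta_*)$. Put $K=2C_0$, and fix $L\ge8$ with $(3/2)^L>K$.

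\step{1}{Improvement of width at a singular point.} Consider a thin sequence with density $\theta\le\theta_*$, having singular points $x_i$ on the slice $t=0$. We claim that $\rho\equiv0$.

Otherwise $\rho(0)>0$ by Corollary \ref{harnack}, so every atom of $\nu_0$ has mass less than $\theta_*$. The points $x_i$ lie in $\Sigma$, hence within $\sigma_i$ of the axis. So we may assume $x_i/\sigma_i\to(0,y)$. By (b), the blow-ups at scale $\sigma_i$ converge to $\cH^1\otimes\nu_0$. The tangent measure of this limit at $(0,y)$ is a line of density $\nu_0(\{y\})<\theta_*$. A diagonal sequence of blow-ups centred at $x_i$ converges to that line. This contradicts Proposition \ref{ereg} if the density is zero, and the minimality of $Q_*$ if it is not.

Thus $\rho\equiv0$, and $z$ is affine and bounded by $C$. Apply (d) with $z_0=z$. Along a subsequence we find geodesics $\ell_i'$, within $C_1\sigma_i$ of $\ell_i$ in the unit ball, about which the width in the unit ball is $o(\sigma_i)$. Here $C_1=C_1(N,M_0)$.

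\step{2}{Fast decay of the width.} Choose geodesics $\ell_{i,0}$ and positive numbers $s_i\to0$ with $w(\ell_{i,0},B_5)\le s_i$. We claim that for $i$ large there are geodesics $\ell_{i,j}$, $j\ge1$, such that
\[
w(\ell_{i,j},B_{5^{1-j}})\le5^{-Lj}s_i,\qquad\dist(\ell_{i,j},\ell_{i,j-1})\le C_15^{-L(j-1)}s_i\quad\text{in }B_{5^{1-j}} .
\]
If not, let $j_i$ be the index after which the construction stops. Blow up at scale $5^{-j_i}$, and put $\sigma_i=5^{(1-L)j_i}s_i$.

This sequence is thin. That is clear if $j_i$ is bounded. Otherwise, apply \eqref{pointwise} about $\ell_{i,j_i-n}$. It shows that the rescaled curvature is at most $C5^{-2n}+o(1)$ away from the axis, for every fixed $n$. By monotonicity the density is at most $\theta_*$. So Step 1 provides the next geodesic, a contradiction.

Fix such an $i$ and write $\mu=\mu_i$. The geodesics $\ell_{i,j}$ converge to a geodesic $\ell$ through $0$, which is within $C5^{-Lj}$ of $\ell_{i,j}$ in $B_{5^{1-j}}$. In Fermi coordinates about $\ell$, put
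\[
s(\tau)=w(\ell,\{|t|\le\tau,\ r\le\tau\}).
\]
This function is nondecreasing. By \eqref{pointwise} about $\ell_{i,j}$,
\begin{equation}\label{fast}
s(\tau)\le C\tau^L\qquad\text{for small }\tau .
\end{equation}

\step{3}{A three-interval inequality.} There is $\delta>0$ such that $s(\tau+d)\le Ks(\tau)$ whenever
\begin{equation}\label{three}
0<2d\le\tau,\qquad\tau+d/\delta\le\delta,\qquad s(\tau+d/\delta)\le\delta d,\qquad s(\tau+3d)\le2K^2s(\tau+d).
\end{equation}
Otherwise take counterexamples with $\delta\to0$. The supremum $s(\tau+d)$ is then approached at points with, say, $\tau<t\le\tau+d$. Blow up at $(\tau-d,0)$ at scale $d$, with $\sigma=s(\tau+3d)/d$.

The sequence is thin, by \eqref{pointwise} at scale $d/(4\delta)$. Its density is positive, since otherwise Proposition \ref{ereg} would exclude the points just mentioned. Moreover $s(\tau+d)/d\ge\sigma/(2K^2)$. So the inequality $s(\tau+d)>2C_0s(\tau)$ contradicts statement 2 of Corollary \ref{harnack}.

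\step{4}{The width vanishes.} Suppose that $s(\tau)>0$ for all $\tau>0$. Then there are arbitrarily small $\tau_1$ such that, with $s_1=s(\tau_1)$,
\[
s\big(\tau_1+s_1^{1/4}\big)\le2s_1 .
\]
Indeed, otherwise iterate $\tau\mapsto\tau+s(\tau)^{1/4}$ from a small $\tau_0$. The values of $s$ at least double each time, so the sum of the steps is at most a constant times the last one. By \eqref{fast} and induction, the iterates stay below $2\tau_0$, while $s$ tends to infinity. This is absurd.

Put
\[
d_j=\min(\sqrt{s_1},\tau_j/3),\qquad\tau_{j+1}=\tau_j-d_j .
\]
We show by induction that $s(\tau_j)\le Ks(\tau_{j+1})$, by checking \eqref{three} for $(\tau,d)=(\tau_{j+1},d_j)$ with $\tau_1$ small. The first two conditions are clear. The third follows from the choice of $\tau_1$ if $d_j=\sqrt{s_1}$, and from \eqref{fast} if $d_j=\tau_j/3$. For the fourth, if $j\le2$ then
\[
s(\tau_j+2d_j)\le2s_1\le2Ks(\tau_j).
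\]
If $j\ge3$, then $\tau_j+2d_j\le\tau_{j-2}$ and $s(\tau_{j-2})\le K^2s(\tau_j)$.

Thus $s(\tau_j)\ge K^{1-j}s_1$, while eventually $\tau_{j+1}=\frac23\tau_j$. This contradicts \eqref{fast} and the choice of $L$.

\step{5}{Conclusion.} We have shown that $s(\tau)=0$ for some $\tau>0$. Near $0$, therefore, $\Sigma\subset\ell$, and \eqref{pointwise} with $\sigma\to0$ shows that $F_A$ is bounded.

Take the radial gauge centred at a point off $\ell$. It is defined outside a closed set of dimension $2$, and in it $A$ is bounded. The structure equation and the Yang-Mills equation hold distributionally across this set. As in Step 3 of Proposition \ref{ereg}, $A$ extends smoothly after a change of gauge.

The stress tensor of $A$ is then divergence free. Applying \eqref{constancy} to its difference with $\mathcal T$, we find $\mu=|F_A|^2d\mathrm{vol}+\theta\cH^1|_\ell$ near $0$, with $\theta$ constant. Proposition \ref{blow}, applied to blow-ups, gives $\theta\in8\pi^2\mathbb Z$. So $0$ is regular, a contradiction. \qed

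\subsection{Cones with flat connection}
Near a regular point, $\lim\tr(F_k\wedge F_k)-\tr(F_A\wedge F_A)$ is a closed current of finite mass carried by $\ell$. It is therefore a constant multiple of $[\ell]$. By \eqref{split} and Proposition \ref{blow}(a), applied to blow-ups, it equals
\begin{equation}\label{chern}
8\pi^2Q\,[\ell]
\end{equation}
for a suitable orientation of $\ell$.

\begin{lemma}\label{cones}
A minimizing limit on $\R^5$ which is a cone is regular outside the origin. If its connection is flat, it is carried by a line.
\end{lemma}
\begin{proof}
The tangent measure of $dr\otimes\nu$ at a point $p\ne0$ is carried by a line. So $p$ is regular by Theorem \ref{allard}.

If the connection is flat, the cone consists of finitely many rays through points $q_j\in\Sp^4$, with signed multiplicities $Q_j\ne0$ given by \eqref{chern}. By Lemma \ref{replace} we may assume that $A_k$ is the product connection on $\{1\le|x|\le2\}$ outside the $\eta$-neighbourhood of the rays. For $k$ large, the tube around the $j$-th ray has charge $Q_j$. Choose a sphere of radius in $[1,1+\eta]$ on which the energy of $A_k$ is bounded independently of $\eta$.

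Let $\Gamma$ be an integral polygonal chain in the ball with boundary $\sum Q_jq_j$. Along each edge put a very thin tube of cut-off instantons of the corresponding charge, and use the product connection elsewhere. Fill the $3\eta$-neighbourhoods of the vertices, including those on the sphere, by Lemma \ref{fill}. This competitor has energy at most $8\pi^2\mathbb M(\Gamma)+C_\Gamma\eta$. Hence $\sum|Q_j|\le\mathbb M(\Gamma)$.

Since $\sum Q_j=0$, both signs occur if there are any rays. Two rays of opposite signs which are not antipodal could be shortened by cutting the corner. So the rays form a line.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mu$ be a minimizing limit of $(A_k)$ on $M^\circ$, and let $S$ be its singular set, which is closed. Suppose that $x_i\in S\setminus\{x\}$ converge to $x\in M^\circ$. Blow up at $x$ at scale $\dist(x_i,x)$. In the limit we obtain a cone, and the rescaled points $x_i$ tend to some $p\in\Sp^4$. The tangent measure of the cone at $p$ is carried by a line. Hence a diagonal sequence of blow-ups centred at $x_i$ contradicts Theorem \ref{allard}. So $S$ is discrete.

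The local smooth extensions of $A$ at regular points are unique up to unique isomorphism, so they patch over $M^\circ\setminus S$. The components $\gamma_j$ of $\Sigma\setminus S$ are properly embedded geodesics, each with constant multiplicity.

Let $B_s(x)$ be a small ball containing no singular point except possibly $x$. Every component of $\Sigma\cap B_s(x)\setminus\{x\}$ which meets $B_{s/2}(x)$ has length at least $s/2$. There are therefore only finitely many of them, which proves statement 1.

Statement 2 follows from \eqref{chern}, since $\mu$ has no atoms. For statement 3, a tangent connection is smooth outside the origin by Lemma \ref{cones}, and it satisfies $\iota_{\partial_r}F=0$. So it is pulled back from a smooth Yang-Mills connection on $\Sp^4$. If it were flat, the point would be regular, by Lemma \ref{cones} and Theorem \ref{allard}. The assertions for closed $M$ follow by compactness. \qed

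\subsection{Proof of Corollary \ref{bernstein}}
We may assume that $A$ is not flat. By monotonicity, the blow-downs of $\mu=|F_A|^2dx$ form a connected set of nonzero cones. One of them is a line, by Lemma \ref{cones}. By Theorem \ref{allard}, a minimizing cone close to a line is regular at its vertex, and hence is a line. So all the blow-downs are lines.

Let $W(s)=1+\inf_\ell w(\ell,B_s)$, where $\ell$ ranges over lines and $B_s\subset\R^5$. Then $W(s)=o(s)$. Fix a point where $F_A\ne0$. By the definition of width, an almost optimal line passes within $CW(s)$ of this point.

Suppose that $W$ is unbounded. Since $W(s)=o(s)$, there are $s_i\to\infty$ with $W(5s_i)\le25W(s_i)$. The blow-downs at scale $s_i$ form a thin sequence with $\sigma_i=W(5s_i)/s_i$. The measure $\cH^1\otimes\nu_0$ in (b) is a translate of a blow-down of $\mu$, so it is a line, and $\rho(0)=0$. By Corollary \ref{harnack} and (d), $W(s_i)=o(W(5s_i))$. This is a contradiction.

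Hence $W$ is bounded. Apply (a) with $\sigma_i=C/s_i$ and scale back. The excess of $A$ with respect to $\ell_i$ is at most $C/s_i$ on a cylinder of length $6s_i$ and radius $\sqrt{s_i}$. These cylinders exhaust $\R^5$. With respect to a limit of the lines $\ell_i$ we therefore have $E=0$ and $B^+=0$. \qed

\appendix
\section{The cone of framed instantons}\label{app}
Let $\cM$ be the moduli space of $SU(N)$-instantons of charge $Q\ge1$ on $\R^4$, framed at infinity, and put $\theta=8\pi^2Q$. Framed $U(N)$-instantons give the same space. We first recall its standard properties \cite{Don,Tau,Mac,Nak94}.

The space $\cM$ is a connected hyperk\"ahler manifold. Its tangent space at $p$ consists of the $L^2$ forms $\beta$ with $d_p^*\beta=d_p^+\beta=0$, which we call harmonic, and it carries the $L^2$ metric. Every tangent vector $\dot p$ has a harmonic representative $\dot p-d_p\xi$, with $\xi\to0$ at infinity. Let $z$ be the mean and $\rho^2$ the variance of $|F_p|^2dy/\theta$. Then $\cM=\R^4\times\cM^0$ with metric
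\begin{equation}\label{metric}
\tfrac\theta2\big(|dz|^2+d\rho^2+\rho^2g_{\mathcal L}\big),
\end{equation}
so that $\cM^0$ is the cone over a Riemannian manifold $\mathcal L$. The normalization follows from $|\iota_vF_p|^2=\frac12|v|^2|F_p|^2$, applied to translations and to the dilation.

If $p$ has small energy outside $B_\lambda$, then for $r\ge C\lambda$ and every harmonic $\beta$,
\begin{equation}\label{decay}
|F_p|\le C\lambda^2r^{-4},\qquad|\beta|\le C\lambda r^{-3}\|\beta\|_{L^2}.
\end{equation}
The first bound is $\epsilon$-regularity after an inversion. For the second, the Weitzenb\"ock formula and the refined Kato inequality give $\Delta|\beta|^{2/3}\ge-C|F_p||\beta|^{2/3}$. One then uses the mean value inequality and the barrier $r^{-2}-C'\lambda^2r^{-4}$.

\begin{proposition}\label{diam}
The diameter of $\mathcal L$ is strictly less than $\pi$. Consequently there is $c_0=c_0(N,Q)\in[0,1)$ such that any $p_1,p_2\in\cM$ are joined by a smooth path of length at most $D(p_1,p_2)$, where
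\begin{equation}\label{defD}
D(p_1,p_2)^2=\tfrac\theta2\big(|z_1-z_2|^2+\rho_1^2+\rho_2^2+2c_0\rho_1\rho_2\big).
\end{equation}
Along this path $|z|\le\max_j|z_j|$ and $\rho\le\max_j\rho_j$.
\end{proposition}
\begin{proof}
The statements about paths follow from the diameter bound: develop onto the plane the cone over a path in $\mathcal L$, and use a segment. We prove the diameter bound.

\step{1}{The resolution.} Consider ADHM data $x=(B_1,B_2,I,J)$, where $B_1,B_2$ are traceless $Q\times Q$ matrices, $I:\mathbb C^N\to\mathbb C^Q$ and $J:\mathbb C^Q\to\mathbb C^N$. For $\zeta\ge0$ let
\[
\mathcal V_\zeta=\big\{[B_1,B_2]+IJ=0,\ \ [B_1,B_1^*]+[B_2,B_2^*]+II^*-J^*J=\zeta\big\}/U(Q).
\]
We use the following known facts.
\begin{itemize}
\item $\mathcal V_0$ is an irreducible affine variety, the quotient of $\{[B_1,B_2]+IJ=0\}$ by $GL(Q,\mathbb C)$. Its regular part is $\cM^0$, isometrically up to a constant factor \cite{Don,Mac,Nak94}. It is normal \cite{CB}.
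\item For $\zeta>0$, $\mathcal V_\zeta$ is a complete connected hyperk\"ahler manifold, hence Ricci flat. There is a proper holomorphic map $\pi:\mathcal V_\zeta\to\mathcal V_0$ with $|\pi(x)|\le|x|$. It is an isomorphism over $\cM^0$ preserving the holomorphic symplectic form \cite{Nak94,Nak99}.
\end{itemize}
We may thus regard $\cM^0$ as an open subset of full measure in each $\mathcal V_\zeta$. The metrics $g_\zeta$ all have the same volume form. By the implicit function theorem, $g_\zeta\to g_0$ smoothly on compact subsets of $\cM^0$ as $\zeta\to0$. We also note that $|x|$ is $1$-Lipschitz on $\mathcal V_\zeta$.

\step{2}{The distances converge.} Let $p,q\in\cM^0$. Write $d_\zeta$ for the distance of $\mathcal V_\zeta$, and $d_0$ for the Riemannian distance of $\cM^0$. Clearly $\limsup d_\zeta(p,q)\le d_0(p,q)$.

For the converse, choose a regular function $h$ on $\mathcal V_0$ which vanishes on the singular set, but not at $p$ or $q$. Normalize it so that $u=-\log|h\circ\pi|\ge1$ on a large $g_\zeta$-ball about $p$, of radius independent of $\zeta$. Since $u$ is superharmonic,
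\[
\int\chi^2|\nabla\log u|^2\le4\int|\nabla\chi|^2
\]
for cut-offs $\chi$ supported in this ball. So $\int|\nabla\log u|$ is bounded, uniformly in $\zeta$, on the ball of half the radius.

Fix small balls about $p$ and $q$. The segment inequality \cite[Theorem 2.11]{CC} provides a minimizing $g_\zeta$-geodesic between a point of each ball, along which $\int|\nabla\log u|$ is bounded independently of $\zeta$. So $|h|$ is bounded below on this geodesic, which therefore stays in a fixed compact subset of $\cM^0$. Letting $\zeta\to0$, and then shrinking the balls, we get $d_0(p,q)\le\liminf d_\zeta(p,q)$.

\step{3}{The limit space.} Let $\mathcal Y$ be a pointed Gromov-Hausdorff limit of $(\mathcal V_\zeta,p)$ as $\zeta\to0$. By Step 2, $(\cM^0,d_0)$ embeds isometrically in $\mathcal Y$.

Its image is dense. Indeed, each set $\cM^0\cap\{|x|\le s\}$ has finite volume, since $\pi$ is proper. The complement in it of a large compact set therefore has small volume. By the Bishop-Gromov inequality, this complement cannot contain almost all of a $g_\zeta$-ball of fixed radius at bounded distance from $p$.

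So $\mathcal Y$ is the completion of $\cM^0$. It is a locally compact metric cone, and so has compact link.

\step{4}{There is no line.} Suppose that $\operatorname{diam}\mathcal L\ge\pi$. Then $\mathcal Y$ contains a line through its vertex. By \cite[Theorem 6.64]{CC}, a limit of complete manifolds of nonnegative Ricci curvature which contains a line splits isometrically as $\R\times\mathcal Y'$.

The coordinate $f$ on the factor $\R$ is affine along geodesics. On $\cM^0$ it is therefore smooth, with nonzero parallel gradient. Let $e$ be the Euler field, so that $\nabla e=\mathrm{id}$, and let $\mathcal I$ be the complex structure of $\mathcal V_0$. Then
\[
df(e)-\sqrt{-1}\,df(\mathcal Ie)
\]
is a nonzero, locally bounded holomorphic function on $\cM^0$, homogeneous of degree one.

By normality it extends to $\mathcal V_0$. By homogeneity it is the restriction of a $GL(Q,\mathbb C)$-invariant linear form in $(B_1,B_2,I,J)$. The only such forms are combinations of $\tr B_1$ and $\tr B_2$, and these vanish. This contradiction completes the proof.
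\end{proof}

\end{document}
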